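\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\title{On the pluripolarity of Green currents of birational mappings of $\mathbb{P}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pd}{{\mathbb{P}^2}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\el}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}

\begin{document}

\begin{abstract}
Let $f$ be an algebraically stable birational map of $\pd$ of degree $d\geq2$, and let $I^\pm$ be the indeterminacy set of $f^{\pm1}$. We prove that the Green currents of $f$ charge a pluripolar set if and only if
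$$\sum d^{-n}\log\big(1+\abs{\log\dist(f^n(I^-),I^+)}\big)=\infty .$$
In that case they are carried by pluripolar sets, and so is every invariant measure of entropy $\log d$. This gives explicit quadratic maps of infinite dynamical energy, which settles a problem left open by Diller, Dujardin and Guedj.
\end{abstract}

\maketitle

\section{Introduction}

The usual way to obtain an invariant measure for a birational map of a surface is to intersect its two Green currents. Their potentials have poles, so an energy hypothesis is made in order to define the intersection. It has been an open problem whether such a hypothesis, in its weakest form, is automatically satisfied. We show that it is not. For stable maps of $\pd$ we also find the exact condition under which the Green currents have a nontrivial non-pluripolar product.\\

Here is the setting. Let $f$ be a birational map of $\pd$ of degree $d\geq 2$, and let $I^+$ and $I^-$ be the indeterminacy sets of $f$ and $f^{-1}$. We always assume that $f$ is (algebraically) {\sl stable}, that is, $\deg f^n=d^n$ for all $n$. Equivalently, $f^n(I^-)$ never meets $I^+$, and then $f^{-1}$ is stable too \cite{df}. Let $\om$ be the Fubini--Study form. Sibony \cite{sib} constructed the Green currents
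$$T^\pm=\lim d^{-n}(f^{\pm n})^*\om=\om+dd^cg^\pm$$
and proved that they give no mass to curves. We put
$$P^\pm=\set{g^\pm=-\infty},\qquad \ell_n=1+\abs{\log\dist(f^n(I^-),I^+)}.$$

Bedford and Diller \cite{bd} proved that if $\sum d^{-n}\ell_n<\infty$, then $T^+\wedge T^-$ is a well defined mixing hyperbolic measure which does not charge pluripolar sets. Dujardin \cite{duj} showed that its entropy is $\log d$, which is the largest possible value \cite{ds}. The condition of \cite{bd} holds for maps defined over a number field \cite{jr}, and for most complex embeddings of a finitely generated field of definition \cite{li}. It fails for some maps which act as a Liouville rotation on an invariant line, see \cite{favre,dg}.

Weaker hypotheses were therefore introduced by Diller and Guedj \cite{dg} and by Diller, Dujardin and Guedj \cite{ddg2}. The {\sl finite dynamical energy} condition of \cite{ddg2} requires in particular that $T^+\wedge T^-$ be defined and give no mass to $P^+$. It yields a mixing measure of maximal entropy which does not charge pluripolar sets \cite{ddg2,ddg3}, and it is still assumed in recent work such as \cite{lz}. Whether a stable map can violate it was left open in \cite{ddg2}.

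Our main result is a dichotomy governed by the series
$$\Sigma(f)=\sum_{n\geq0}\frac{\log \ell_n}{d^n},$$
which has one more logarithm than that of Bedford and Diller. We write $\langle T^+\wedge T^-\rangle$ for the non-pluripolar product \cite{bt,begz}, which is always defined.

\begin{theo}\label{theo_main}
Let $f$ be a stable birational map of $\pd$ of degree $d\geq2$.
\begin{enumerate}[\em i.]
\item If $\Sigma(f)<\infty$, then $T^+$ and $T^-$ give no mass to pluripolar sets, and $\langle T^+\wedge T^-\rangle$ is an invariant probability measure.
\item If $\Sigma(f)=\infty$, then $T^\pm$ is carried by the pluripolar set $P^\pm$, and $\langle T^+\wedge T^-\rangle=0$. Moreover, either $g^+\notin L^1(T^-\wedge\om)$ or $T^+\wedge T^-$ is carried by $P^+$. In particular $f$ has infinite dynamical energy.
\item If $\Sigma(f)=\infty$, every invariant probability measure of entropy $\log d$ is carried by $P^+\cap P^-$.
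\end{enumerate}
\end{theo}

By item iii.\ and the results of \cite{ddg2,ddg3} just quoted, a map with $\Sigma(f)=\infty$ is not even birationally conjugate to a stable map of finite dynamical energy. Such maps occur in a very simple family. Let $\norm{t}$ denote the distance from a real number $t$ to $\mathbb{Z}$.

\begin{theo}\label{theo_example}
For irrational $\theta$, the quadratic birational map
$$f_\theta(x,y)=\Big(2\cos\pi\theta-\frac{x}{x^2+y^2},\ \frac{2y}{x^2+y^2}\Big)$$
is stable. One has $\Sigma(f_\theta)=\infty$ if and only if $\sum_{n\geq1} 2^{-n}\log\abs{\log\norm{n\theta}}=\infty$, which holds on a dense $G_\delta$ set of parameters. For these parameters:
\begin{enumerate}[\em i.]
\item $g^+\notin L^1(T^-\wedge\om)$ and $g^-\notin L^1(T^+\wedge \om)$, so the classical product $T^+\wedge T^-$ is not defined;
\item no invariant probability measure of entropy $\log 2$ has finite Lyapunov exponents.
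\end{enumerate}
\end{theo}

Guedj \cite{guedj} conjectured that a rational map with a dominant dynamical degree has a hyperbolic measure whose entropy is the logarithm of that degree. Thus, already for quadratic birational maps of the plane, this can only be true if infinite exponents are allowed. We do not discuss the existence of a measure of entropy $\log d$, nor the ergodic properties of the measure in Theorem \ref{theo_main}.i.\\

Our argument has a parallel in the work of Dinh, Dujardin and Sibony \cite{dds}, whose terminology we borrow. For certain polynomial maps they cut the Green current near infinity according to itineraries. Each piece is obtained from a sequence of graph transforms, its weight is the product of their relative degrees, and it is pluripolar when the attraction to the indeterminacy points beats the degrees \cite[\S\S3.2, 4.2]{dds}.

A birational map comes with no family of bidisks, so we use the sublevel sets of the potentials instead. If $\ell_j$ is huge, then $f$ is very close to a sequence of maps whose composition loses a proportion comparable to $d^{-j}$ of its degree at each step. Where the potential is not too negative, the approximation is valid for about $\log \ell_j$ steps. On that region the pull-back can therefore be replaced by a graph transform of relative degree about $\exp(-cd^{-j}\log\ell_j)$. The product of these numbers vanishes when $\Sigma(f)=\infty$. A loss of degree is also known to concentrate mass in dimension one, by the work of DeMarco \cite{demarco}. Our entropy estimate combines these graph transforms with Gromov's volume argument \cite{gromov}.\\

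In \S\ref{sec_gt} we construct the graph transforms and state two technical theorems. We deduce Theorems \ref{theo_main} and \ref{theo_example} from them in \S\ref{sec_dich}. They are proved in \S\ref{sec_div} and \S\ref{sec_conv} respectively.

\section{Graph transforms of small degree}\label{sec_gt}

We begin with notation. Points $x,y\in\pd$ are represented by unit vectors $X,Y\in\mathbb{C}^3$. We use the distance $\dist(x,y)=\norm{X\wedge Y}\leq1$, and $B(x,r)$ is the closed ball. We normalize $dd^c$ so that $\om=dd^c\log\norm{\cdot}$ has mass 1, and we write $\om_v=\om+dd^cv$. The letters $C,c$ denote positive constants which depend only on $f$ and may change at each occurrence.

Let $F$ be a homogeneous lift of $f$ which maps the unit ball into itself. Put
$$\gamma^+(x)=\frac1d\log\norm{F(X)}\leq0,\qquad \ell^\pm(x)=1+\abs{\log\dist(x,I^\pm)} .$$
The \L ojasiewicz inequality gives, for $x\notin I^+$,
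\begin{equation}\label{eq_gamma}
-C\ell^+(x)\leq\gamma^+(x)\leq C-\ell^+(x)/d,
\end{equation}
\begin{equation}\label{eq_lip}
f \text{ is } e^{C\ell^+(x)}\text{-Lipschitz on } B\big(x,e^{-\ell^+(x)}\big).
\end{equation}

For an $\om$-psh function $v$, let
$$\el v=\gamma^++\frac1d\, v\circ f,\quad\text{so that}\quad \om_{\el v}=\frac1d f^*\om_v .$$
The functions $g_n^+=\el^n0$ decrease to $g^+$, and $\el g^+=g^+$. We have $\el^nv=g_n^++d^{-n}v\circ f^n$, and we put $T_n^+=\om_{g_n^+}$. Near a point where $g_n^+$ is finite, the maps $f,\dots,f^n$ are holomorphic. The objects $\gamma^-$, $g_n^-$, $T_n^-$ are defined in the same way from $f^{-1}$.

Recall that $\langle \om_u\wedge \om_v\rangle$ is the increasing limit, as $M\to\infty$, of the measures
$$\mathbf{1}_{\set{u>-M,\ v>-M}}\ \om_{\max(u,-M)}\wedge\om_{\max(v,-M)} .$$
It is local, has mass at most 1, and does not charge pluripolar sets \cite{bt,begz}.\\

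Let $\V$ be the class of $\om$-psh functions $v\leq0$ such that $e^v$ is continuous. It is preserved by $\el$.

\begin{defi}\label{def_comp}
The map $f$ is compressible if for all $M\geq1$ and $\eta>0$ there exist $N_0$ and $L$ with the following property. For every $N\geq N_0$ and $v\in\V$ there is $v^\flat\in\V$ such that $v^\flat\geq-L$ and
\begin{equation}\label{eq_comp}
\om_{\el^Nv}\leq\eta\,\om_{v^\flat}\quad\text{on the open set }\set{\el^Nv>-M}.
\end{equation}
\end{defi}

Since $\el(\V)\subset\V$, it is enough to check this for $N=N_0$. The operation $v\mapsto v^\flat$ is our graph transform, and $\eta$ is its relative degree. The basic source of graph transforms is the following.

\begin{prop}\label{prop_gt}
There are constants $C_0,C_1$ with the following property. Let $N,M\geq1$ and $0<\e,r\leq1$, and put $\eta=r+2\e$. Let $f_1,\dots,f_N$ be birational maps of degree $d$, with lifts $F_k$ mapping the unit ball into itself. Assume that
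$$\norm{F_k-F}\leq \exp(-C_1d^NM/\e)\text{ on the unit ball},\qquad \deg(f_N\circ\cdots\circ f_1)\leq rd^N .$$
Then for every $v\in\V$ there exists $v^\flat\in\V$ which satisfies \eqref{eq_comp} and, on all of $\pd$,
\begin{equation}\label{eq_lower}
\eta v^\flat\geq\max\big((1+\e)\el^Nv,\,-2M/\e\big)-C_0 .
\end{equation}
\end{prop}

\begin{proof}
Let $K$ be the compact set $\set{g_N^+\geq-M/\e}$. Above $K$ we have $\norm{F^N(X)}\geq\kappa$, where $\kappa=\exp(-d^NM/\e)$. Put $G=F_N\circ\cdots\circ F_1$ and $\hat g(x)=d^{-N}\log\norm{G(X)}\leq0$.

On the unit ball $\norm{G-F^N}\leq C^N\kappa^{C_1}$. Both maps are homogeneous of degree $d^N$, so by the Cauchy inequalities the same bound holds for the derivatives of order at most 2 of $G-F^N$, while those of $F^N$ are bounded by $C^N$. Hence the $C^2$ norm of $\hat g-g_N^+$ on $K$ is at most $C^N\kappa^{C_1-3}$. Since $\kappa\leq\min(e^{-N},\e)$, for $C_1$ large we get
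\begin{equation}\label{eq_close}
\abs{\hat g-g_N^+}<1\quad\text{and}\quad T_N^+\leq\om_{\hat g}+\e\om\quad\text{near }K .
\end{equation}

Write $G=PG'$, where $P$ is the greatest common divisor of the components of $G$, and $\deg G'=r'd^N$ with $r'\leq r$. Accordingly
$$\hat g=(1-r')h_1+r'h_2+a .$$
Here $h_1,h_2$ are $\om$-psh with supremum 0, the current $(1-r')\om_{h_1}$ is supported in $\set{P=0}$, and $a$ is a constant. The integrals of $h_1$ and $h_2$ are bounded below by a universal constant. As $\hat g\leq 0$, we obtain $a\leq C_0-1$ for a universal $C_0\geq1$. So $r'h_2>g_N^+-C_0$ near $K$. Define
$$\varphi=\max(r'h_2,\,-M/\e-C_0).$$
This function is continuous and nonpositive, $r\om+dd^c\varphi\geq0$, and $\varphi\geq g_N^+-C_0$ everywhere. Near $K$ we have $\varphi=r'h_2$ and $P\neq0$, so \eqref{eq_close} gives
\begin{equation}\label{eq_phi}
T_N^+\leq(r+\e)\om+dd^c\varphi\quad\text{near }K.
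\end{equation}

Now put
$$w=\max\big(d^{-N}v\circ f^N+\e g_N^+,\,-M\big),\qquad v^\flat=(\varphi+w)/\eta .$$
Outside $K$ the function $w$ equals $-M$. Near $K$ it is continuous and $dd^cw\geq-T_N^+-\e\om$. By \eqref{eq_phi}, $v^\flat$ belongs to $\V$.

The set $\set{\el^Nv>-M}$ is contained in $K$. On it the first entry of the maximum defining $w$ is at least $\el^Nv$, so it is the larger one. There \eqref{eq_phi} yields
$$\eta\,\om_{v^\flat}\geq T_N^++\e\om+dd^cw=\om_{\el^Nv}+\e T_N^+ ,$$
which proves \eqref{eq_comp}. Finally, \eqref{eq_lower} follows by adding the lower bounds for $\varphi$ and $w$.
\end{proof}

We will apply this at the times when the orbit of $I^-$ comes much closer to $I^+$ than before. Put $\Lambda_j=\ell_0+\cdots+\ell_{j-1}$. We call $j\geq1$ a {\sl record} if
$$\log\ell_j\geq d^{j/2}\quad\text{and}\quad\Lambda_j\leq\ell_j^{2/3}.$$

\begin{lem}\label{lem_record}
If $\Sigma(f)=\infty$, then the sum of $d^{-j}\log\ell_j$ over all records $j$ is infinite.
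\end{lem}

\begin{proof}
Let $b_j=\log\Lambda_{j+1}\geq\log\ell_j$. If $j$ is a record, then $b_j\leq1+\log\ell_j$. Otherwise $b_j\leq 1+d^{j/2}+\frac32b_{j-1}$. Multiplying by $d^{-j}$ and summing, we get for every $n$
$$\Big(1-\frac{3}{2d}\Big)\sum_{j\leq n}d^{-j}b_j\leq C+\sum_{j\text{ record}}d^{-j}\log\ell_j .\qedhere$$
\end{proof}

Here are the two technical results of the paper. Their proofs are given in \S\ref{sec_div} and \S\ref{sec_conv}.

\begin{thm}\label{thm_div}
If $\Sigma(f)=\infty$, then $f$ and $f^{-1}$ are both compressible.
\end{thm}

The measure $T_n^+\wedge T_m^-$ is the image under $f^m$ of $T^+_{n+m}\wedge\om$. It is an absolutely continuous probability measure.

\begin{thm}\label{thm_conv}
If $\Sigma(f^{-1})<\infty$, then
$$\lim_{M\to\infty}\ \sup_{n,m\geq0}\ (T_n^+\wedge T_m^-)\big(\set{g_n^+\leq-M}\big)=0 .$$
\end{thm}

\section{The dichotomy}\label{sec_dich}

\subsection{Mass on pluripolar sets}

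For a compressible map, the Green current lives on its polar set even after intersection with another current.

\begin{prop}\label{prop_polar}
Assume that $f$ is compressible, and let $S$ be a positive closed $(1,1)$-current on $\pd$.
\begin{enumerate}[\em i.]
\item For every $M\geq1$, the measure $\om_{\max(g^+,-M)}\wedge S$ gives no mass to $\set{g^+>-M}$.
\item If $g^+\in L^1(S\wedge\om)$, then $T^+\wedge S$ is carried by $P^+$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $S$ has mass 1. Fix $M\geq1$. In case i.\ put $u_n=\max(g_n^+,-M)$, and in case ii.\ put $u_n=g_n^+$. Let $u$ be the decreasing limit of $u_n$. The functions $\psi_n=\max(g_n^++M,0)$ are continuous and $\om$-psh, take values in $[0,M]$, and decrease to $\psi=\max(g^++M,0)$. We have
$$\int\psi\,\om_u\wedge S\leq\int\psi_n\,\om_u\wedge S\leq\int\psi_n\,\om_{u_n}\wedge S+\int(u_n-u)\,\om\wedge S .$$
For the second inequality, approximate $\psi_n$ uniformly by smooth $\om$-psh functions, integrate by parts, and use $u\leq u_n$.

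The last integral tends to 0. Let $\eta>0$. For large $n$, Definition \ref{def_comp} with $v=0$ provides a continuous $\om$-psh function $w$ such that $\om_{u_n}=T_n^+\leq\eta\,\om_w$ on $\set{\psi_n>0}$. Hence $\int\psi_n\,\om_{u_n}\wedge S\leq M\eta$. It follows that $\int\psi\,\om_u\wedge S=0$, which proves both items.
\end{proof}

\begin{proof}[Proof of items i.\ and ii.\ of Theorem \ref{theo_main}]
Assume $\Sigma(f)=\infty$. By Theorem \ref{thm_div}, Proposition \ref{prop_polar} applies to $f$ and to $f^{-1}$. Its second item with $S=\om$ shows that $T^\pm$ is carried by $P^\pm$, and with $S=T^-$ it gives the assertion on $T^+\wedge T^-$. Its first item with $S=\om_{\max(g^-,-M)}$ gives $\langle T^+\wedge T^-\rangle=0$. This proves ii.

Next assume $\Sigma(f^{-1})<\infty$, and let $\delta(M)$ be the supremum in Theorem \ref{thm_conv}. Let $\chi:\mathbb{R}\to[0,1]$ be continuous, equal to 1 on $[-M,0]$ and to 0 on $(-\infty,-2M]$. Put $u_n^\pm=\max(g_n^\pm,-2M)$. Taking $m=0$ we get
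$$\int\chi(u_n^+)\,\om_{u_n^+}\wedge\om\geq1-\delta(M).$$
The functions $u_n^\pm$ are uniformly bounded and decrease, so they converge in capacity. By the Bedford--Taylor convergence theorem for quasi-continuous test functions (see \cite{bt} and \cite[Chapter 4]{gz}) we can let $n\to\infty$. Letting then $M\to\infty$, we find that $\langle T^+\wedge\om\rangle$ has mass 1. This measure is dominated by $T^+\wedge\om$, so the two are equal, and $T^+$ does not charge pluripolar sets.

In view of ii., $\Sigma(f^{-1})<\infty$ thus implies $\Sigma(f)<\infty$. By symmetry the two conditions are equivalent. So if $\Sigma(f)<\infty$, Theorem \ref{thm_conv} applies to both $f$ and $f^{-1}$. Then neither Green current charges pluripolar sets, and
$$\int\chi(u_n^+)\chi(u_n^-)\,\om_{u_n^+}\wedge\om_{u_n^-}\geq 1-o(1)\quad\text{as }M\to\infty,$$
uniformly in $n$. Passing to the limit as above, we see that $\langle T^+\wedge T^-\rangle$ has mass 1. It gives no mass to curves. Off a curve, $f$ is a biholomorphism with $f^*T^+=d\cdot T^+$ and $f^*T^-=d^{-1}T^-$, so this measure is invariant.
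\end{proof}

\subsection{Measures of maximal entropy}

An invariant measure is a probability measure $\nu$ such that $\nu(I^+)=0$ and $f_*\nu=\nu$. We need a weighted form of Gromov's inequality \cite{gromov}.

\begin{lem}\label{lem_gromov}
Let $\Phi=f^N$, let $\psi$ be a bounded $\om$-psh function, and put $S_n\psi=\sum_{i<n}\psi\circ\Phi^i$. For every invariant measure $\nu$,
$$h_\nu(\Phi)+\int\psi\,d\nu\leq\limsup_{n\to\infty}\frac1n\log\int e^{S_n\psi}\Big(\sum_{i<n}(\Phi^i)^*\om\Big)^2 ,$$
where the last integral is taken off the indeterminacy points.
\end{lem}

\begin{proof}
By ergodic decomposition it suffices to treat an ergodic measure $\nu$ of $\Phi$, carried by points whose $f$-orbit avoids $I^+$. Let $a<h_\nu(\Phi)$ and $b<\int\psi\,d\nu$. We apply Birkhoff's theorem, and Katok's entropy formula \cite[Theorem 1.1]{katok} for the shift on sequences of points of $\pd$. They give $r>0$ and, for all large $n$, an $(n,3r)$-separated set of at least $e^{na}$ points $x$ with $S_n\psi(x)\geq nb$.

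Let $\Gamma\subset(\pd)^n$ be the closure of the set of orbits of length $n$. It is an analytic surface. For each $x$ as above, take unitary affine coordinates $z_i$ centered at $\Phi^i(x)$, and let $U_x=\set{\sum\abs{z_i}^2<r^2}$. These balls are disjoint. The function $\Psi=\sum(\psi(z_i)+\abs{z_i}^2)$ is psh on $U_x$. By the mean value inequality for nonnegative psh functions on an analytic surface, the integral of $e^\Psi$ over $\Gamma\cap U_x$ for the Euclidean volume is at least $\frac{\pi^2}{2}r^4e^{\Psi(0)}$.

On $U_x$ the Euclidean metric and the product metric are comparable, uniformly in $n$, and $\Psi\leq\sum\psi(z_i)+r^2$. Summing over $x$, we see that the integral in the statement is at least $cr^4e^{n(a+b)}$.
\end{proof}

\begin{proof}[Proof of item iii.\ of Theorem \ref{theo_main}]
Fix $M\geq1$ and $\eta>0$. By Theorem \ref{thm_div} we can apply Definition \ref{def_comp} with $M+1$ and $\eta$. Choose $N\geq N_0$ so that $D=d^N$ is larger than $L$ and $e^M$. Put $\Phi=f^N$ and $\psi=\max(g^++M,0)$.

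For an itinerary $J\subset\set{0,\dots,m-1}$, let $E_J$ be the set of points $x$ whose $f$-orbit avoids $I^+$ and such that $g^+(\Phi^j(x))>-M$ for all $j\in J$. We claim that
\begin{equation}\label{eq_itinerary}
\int_{E_J}(\Phi^m)^*\om\wedge\om\leq D^m\eta^{\abs{J}} .
\end{equation}
Put $v_m=0$ and define backwards $v_j=v_{j+1}^\flat$ if $j\in J$, and $v_j=\el^Nv_{j+1}$ otherwise. Since $\el^N(g^+-L)=g^+-L/D$, we get by induction
$$v_j\geq g^+-L\quad\text{and}\quad \el^Nv_{j+1}\geq g^+-1 .$$
Let $x\in E_J$. Near $\Phi^j(x)$, the current $D^{-1}\Phi^*\om_{v_{j+1}}$ equals $\om_{v_j}$ if $j\notin J$, and by \eqref{eq_comp} it is at most $\eta\,\om_{v_j}$ if $j\in J$. Pulling back these relations, we obtain $D^{-m}(\Phi^m)^*\om\leq\eta^{\abs J}\om_{v_0}$ near $x$. As $\om_{v_0}$ has mass 1, the claim follows.

Almost everywhere $e^{S_m\psi}\leq\sum_Je^{M\abs J}\mathbf{1}_{E_J}$. So \eqref{eq_itinerary} gives
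$$\int e^{S_m\psi}(\Phi^m)^*\om\wedge\om\leq D^m(1+\eta e^M)^m .$$
Let $0\leq i\leq k<n$ and $m=k-i$. Changing variables by the birational map $\Phi^i$, we get
$$\int e^{S_n\psi}(\Phi^k)^*\om\wedge(\Phi^i)^*\om\leq e^{M(n-m)}D^m(1+\eta e^M)^m\leq D^n(1+\eta e^M)^n .$$
Lemma \ref{lem_gromov} now shows that every invariant measure satisfies
$$Nh_\nu(f)+\int\psi\,d\nu\leq N\log d+\eta e^M .$$
If $h_\nu(f)=\log d$, then $\int\psi\,d\nu\leq\eta e^M$. Since $\eta$ and $M$ are arbitrary, $\nu(P^+)=1$.

No invariant measure has entropy larger than $\log d$, so $\nu$ has no atoms. Hence it charges neither $I^-$ nor the curves contracted by $f$. It is therefore invariant under $f^{-1}$, with the same entropy. As $f^{-1}$ is compressible, $\nu(P^-)=1$.
\end{proof}

\subsection{Examples}

As in \cite{favre,dg}, the approach to the indeterminacy set will be controlled by a rotation on an invariant line. The additional feature of $f_\theta$ is that the line at infinity is contracted both by the map and by its inverse.

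\begin{proof}[Proof of Theorem \ref{theo_example}]
Let $t=2\cos\pi\theta$. We have $f=f_\theta=A\circ\sigma$, where $A(x,y)=(t-x,2y)$ and $\sigma$ is the involution $(x,y)\mapsto(x,y)/(x^2+y^2)$. In homogeneous coordinates,
$$f[x:y:z]=[t(x^2+y^2)-xz:2yz:x^2+y^2].$$
So $I^+$ consists of $p=[0:0:1]$ and $[1:\pm i:0]$. The line $\set{z=0}$ is contracted to $q=[t:0:1]$, and the lines $\set{x=\pm iy}$ are contracted to $[\mp i:2:0]$. These three points form $I^-$, and $f$ maps the last two to $q$. The line $\set{y=0}$ is invariant, and
$$f^n(q)=[\sin(n+2)\pi\theta:0:\sin(n+1)\pi\theta].$$
For irrational $\theta$ this point is never in $I^+$, so $f$ is stable. Moreover $e^{-\ell_n}$ is comparable to $\min(\norm{(n+1)\theta},\norm{(n+2)\theta})$, which gives the criterion for $\Sigma(f)=\infty$. The terms of the series in the statement are continuous on the irrationals, and near each rational number one of them tends to $+\infty$. So the series diverges on a dense $G_\delta$ set. We now assume that it diverges.\\

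To prove i., let $j$ be a large record (Lemma \ref{lem_record}). Since $\ell_j>\ell_{j-1}$, the distance from $f^j(I^-)$ to $I^+$ is $\dist(f^j(q),p)$. By \eqref{eq_lip}, on a ball of radius $e^{-C\Lambda_j}$ about $q$ we have
$$\dist(f^j(\cdot),p)\leq e^{C\Lambda_j}\dist(\cdot,q)+e^{1-\ell_j}.$$
Using $g^+\leq2^{-j}\gamma^+\circ f^j$ and \eqref{eq_gamma}, we obtain
$$g^+\leq2^{-j-1}\big(\max(\log\dist(\cdot,q),-\ell_j)+C\Lambda_j\big).$$
For $C$ large this holds on all of $\pd$, since the right hand side is nonnegative outside that ball. We insert it in the inequality $g^+\leq2^{-j-1}\gamma^++\frac12g^+\circ f$. As $\set{z=0}$ is contracted to $q$, we have $\norm{F}\dist(f(\cdot),q)\leq C\abs z$ on the unit sphere. Hence
\begin{equation}\label{eq_line}
g^+\leq\e u+C\Lambda_j,\quad\text{where }\e=2^{-j-2}\text{ and }u=\max(\log\abs z,-\ell_j).
\end{equation}
The map $A^{-1}f^{-1}A=A^{-1}\circ\sigma$ is given by the formula for $f$ with $2y$ replaced by $y/2$. This changes neither $I^+$ nor the orbit of $q$, and $A$ preserves $\set{z=0}$. So \eqref{eq_line} holds for $g^-$ as well.

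For $\om$-psh functions $v,w$, let $\mathcal{E}(v,w)=-\int v\,\om_w\wedge\om-\int w\,\om^2\in(-\infty,+\infty]$. This expression is symmetric, by the symmetry of the Green kernel of the Laplacian. It is therefore decreasing in each argument. The current $\om_u$ is supported in $\set{u=-\ell_j}$, and $\om_{\e u}\geq\e\om_u$. Thus
$$\mathcal{E}(g^+,g^-)\geq\mathcal{E}(\e u,\e u)-C\Lambda_j\geq4^{-j-2}\ell_j-C\ell_j^{2/3}.$$
Since $4^j\leq(\log\ell_j)^4$, the right hand side tends to infinity along the records. So $\mathcal{E}(g^+,g^-)=\infty$, which is item i.\\

Let $\nu$ be an invariant measure of entropy $\log2$. By Theorem \ref{theo_main}.iii.\ and \eqref{eq_gamma}, for $\nu$-a.e.\ point $a$ we have $\sum2^{-n}\ell^+(f^n(a))=\infty$. In particular $\ell^+(f^n(a))/n$ is unbounded. Up to linear maps in the source and target, $f$ is the standard involution $(x,y)\mapsto(1/x,1/y)$, so $\norm{Df}\geq c/\dist(\cdot,I^+)$. Therefore
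$$\frac{c}{\dist(f^n(a),I^+)}\leq\norm{D_{f^n(a)}f}\leq\norm{D_af^{n+1}}\,\norm{(D_af^n)^{-1}} .$$
So $\frac1n\log\big(\norm{D_af^n}+\norm{(D_af^n)^{-1}}\big)$ is unbounded for $\nu$-a.e.\ $a$. This is item ii.
\end{proof}

\begin{example}
Let $\theta=\sum1/n_k$, where $n_1=4$ and $\log_2\log_2\log_2n_{k+1}=\alpha n_k$. Then $\norm{n_k\theta}\leq2n_k/n_{k+1}$, while $\norm{n\theta}\geq1/(2n_k)$ for $1\leq n<n_k$. For $\alpha=1$ we get $\Sigma(f_\theta)=\infty$.

For $\alpha=3/4$ we get $\Sigma(f_\theta)<\infty$, but $n_k-2$ is a record for all large $k$. The proof of Theorem \ref{theo_example}.i.\ only uses the existence of infinitely many records. So for this map the classical product $T^+\wedge T^-$ is not defined, and yet $\langle T^+\wedge T^-\rangle$ is an invariant probability measure.
\end{example}

\section{Sequences of graph transforms}\label{sec_div}

This section contains the proof of Theorem \ref{thm_div}.

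\subsection{Closing an orbit of indeterminacy}

If the orbit of $I^-$ nearly hits $I^+$, we perturb $f$ at every step so that it hits exactly. Working with a sequence of maps spares us any transversality argument.

\begin{prop}\label{prop_closing}
There is a constant $C_2$ with the following property. Let $j\geq1$ and $N\geq j+2$ be such that $\ell_j\geq C_2N\Lambda_j$. Then there are unitary matrices $A_1,\dots,A_N$ with $\norm{A_k-\id}\leq e^{-\ell_j/2}$ such that the maps $f_k=A_k\circ f$ satisfy
$$\deg(f_N\circ\cdots\circ f_1)\leq d^N\exp\Big(-\frac{N-j-1}{2d^{j+2}}\Big).$$
\end{prop}

\begin{proof}
Choose $q\in I^-$ and $p\in I^+$ with $\dist(f^j(q),p)=e^{1-\ell_j}$. For $1\leq k\leq N-j$, consider the points
$$x_{k,0}=A_k(q),\qquad x_{k,i}=f_{k+i}(x_{k,i-1})\quad(1\leq i\leq j).$$
We construct the matrices so that $x_{k,i}\notin I^+$ for $i<j$, and $x_{k,j}=p$.

Take $A_1=\cdots=A_j=\id$. Suppose that $A_1,\dots,A_{k+j-1}$ are within distance $\tau$ of the identity, where $e^{-\ell_j}\leq\tau\leq e^{-\ell_j/2}$. By \eqref{eq_lip} and induction on $i<j$,
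$$\dist(x_{k,i},f^i(q))\leq e^{C\Lambda_i}\tau\leq e^{-\ell_i},$$
provided $C_2$ is large. In particular $x_{k,i}\notin I^+$, and $\dist(f(x_{k,j-1}),p)\leq e^{C\Lambda_j}\tau$. We choose a unitary $A_{k+j}$ sending $f(x_{k,j-1})$ to $p$, with $\norm{A_{k+j}-\id}\leq 2e^{C\Lambda_j}\tau$. Starting from $\tau=e^{-\ell_j}$, the value of $\tau$ never exceeds $e^{CN\Lambda_j-\ell_j}\leq e^{-\ell_j/2}$. So the construction can be carried to the end.\\

We now estimate the degrees. Let $\phi_0$ parametrize a generic line, and let $\phi_k=f_k\circ\phi_{k-1}$. We view $\phi_k$ as a triple of binary forms without common factor, of degree $a_k=\deg(f_k\circ\cdots\circ f_1)$. The common factor of the components of $F\circ\phi_{k-1}$ has degree $b_k=da_{k-1}-a_k$.

For $x\in\pd$, let $m_k(x)$ be the degree of the divisor on $\mathbb{P}^1$ obtained by pulling back the ideal of $x$ by $\phi_k$. It is the degree of $\gcd(\lambda_1\circ\phi_k,\lambda_2\circ\phi_k)$, where $\lambda_1,\lambda_2$ are independent linear forms vanishing at $x$. We make three observations.
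\begin{itemize}
\item[-] Since $F$ vanishes above $p$, we have $b_{k+1}\geq m_k(p)$.
\item[-] If $x\notin I^+$, then $f_{k+1}$ is holomorphic at $x$, so $m_{k+1}(f_{k+1}(x))\geq m_k(x)$.
\item[-] Since $q\in I^-$, some curve $\set{Q=0}$ is contracted by $f$ to $q$. If $\lambda$ is a linear form vanishing at $A_k(q)$, then $Q$ divides $\lambda\circ A_k\circ F$. Composing with $\phi_{k-1}$ and removing the common factor, we get $m_k(A_k(q))\geq a_{k-1}-b_k$.
\end{itemize}
Following the points $x_{k,i}$, we deduce that
$$b_k+b_{k+j+1}\geq a_{k-1}\qquad(1\leq k\leq N-j-1).$$
Let $t_k=\log(da_{k-1}/a_k)\geq b_k/(da_{k-1})$. Since $a_{k+j}\leq d^{j+1}a_{k-1}$, we obtain $t_k+t_{k+j+1}\geq d^{-j-2}$. Summing over $k$ gives $2\log(d^N/a_N)\geq(N-j-1)d^{-j-2}$.
\end{proof}

\subsection{Composition of the transforms}

A single record may give a relative degree close to 1, so we have to compose many of them.

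\begin{proof}[Proof of Theorem \ref{thm_div}]
For a record $j$, let $N_j$ be the integer part of $\log\ell_j/(10\log d)$. If $i<j$ are records, then $\log\ell_i\leq\frac23\log\ell_j$. Hence
\begin{equation}\label{eq_sumN}
\prod_{i\leq j,\ i\text{ record}}d^{N_i}\leq\ell_j^{3/10}.
\end{equation}
If $j$ is a large record, then $N_j\geq2j+2$ and $\ell_j\geq C_2N_j\Lambda_j$. Proposition \ref{prop_closing} gives $N_j$ maps with lifts within $Ce^{-\ell_j/2}$ of $F$, whose composition has degree at most $r_jd^{N_j}$, where
$$r_j=\max\big(1/2,\ \exp(-cd^{-j}\log\ell_j)\big).$$
A birational map of $\pd$ has the same degree as its inverse. So the maps $f^{-1}\circ A_k^{-1}$, taken in reverse order, play the same role for $f^{-1}$. The rest of the proof uses nothing else, and we write it for $f$.

Put $\e_j=2^{-j}$ and $\eta_j=r_j+2\e_j$. By Lemma \ref{lem_record}, the sum of $1-r_j$ over the records is infinite. So every tail of the product $\prod\eta_j$ is zero.\\

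Fix $M\geq1$ and $0<\eta<1/2$. Choose consecutive records $j_1<\cdots<j_s$, where $j_1$ is large and $s$ is minimal such that $\eta_{j_1}\cdots\eta_{j_s}\leq\eta$. This product is then at least $\eta/2$. From now on we write $N_k,\e_k,\eta_k$ for $N_{j_k},\e_{j_k},\eta_{j_k}$. Put
$$n_k=N_1+\cdots+N_{k-1},\qquad M_k=\Big(\frac{4M}{\eta}+4C_0\Big)d^{n_k},\qquad B_k=\prod_{i=k}^s\frac{1+2\e_i}{\eta_i},$$
with $B_{s+1}=1$. For $j_1$ large we have $1\leq B_k\leq4/\eta$ and $d^{N_k}\geq8$. By \eqref{eq_sumN} and the definition of a record,
$$d^{N_k}M_k/\e_k\leq(4M/\eta+4C_0)\,\ell_{j_k}^{3/10}(\log\ell_{j_k})^2 .$$
This is much smaller than $\ell_{j_k}$ if $j_1$ is large in terms of $M$ and $\eta$. So Proposition \ref{prop_gt} applies with the parameters $N_k,M_k,\e_k$, for every $k$.

Let $v\in\V$. Put $u_{s+1}=v$, and let $u_k$ be the image of $u_{k+1}$ under the $k$-th of these graph transforms. Put also $y_k=\el^{N_k+\cdots+N_s}v$ and $y_{s+1}=v$. We claim that
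$$u_k\geq B_ky_k-4C_0 .$$
This is clear for $k=s+1$. If it holds for $k+1$, then, since $g^+_{N_k}\leq0$ and $B_{k+1}\geq1$,
\begin{equation}\label{eq_depth}
\el^{N_k}u_{k+1}\geq B_{k+1}y_k-4C_0d^{-N_k}.
\end{equation}
By \eqref{eq_lower} we get $u_k\geq B_ky_k-2(8C_0d^{-N_k}+C_0)$, and the claim follows.

Let $x$ be such that $y_1(x)>-M$, and let $x_k=f^{n_k}(x)$. Then $y_k(x_k)>-Md^{n_k}$, so $\el^{N_k}u_{k+1}(x_k)>-M_k$ by \eqref{eq_depth}. Hence
$$d^{-N_k}(f^{N_k})^*\om_{u_{k+1}}\leq\eta_k\,\om_{u_k}\quad\text{near }x_k .$$
Pulling back these inequalities to a neighborhood of $x$, we obtain $\om_{y_1}\leq\eta\,\om_{u_1}$ there. By \eqref{eq_lower}, $u_1$ is bounded below independently of $v$. So Definition \ref{def_comp} is satisfied with $N_0=N_1+\cdots+N_s$ and $v^\flat=u_1$.
\end{proof}

\section{A priori bounds in the convergent case}\label{sec_conv}

This section contains the proof of Theorem \ref{thm_conv}. We write $h=f^{-1}$ and $\ell'_n=\max_{p\in I^+}\ell^-(h^n(p))$. The hypothesis is that $\sum d^{-n}\log\ell_n'<\infty$.

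\subsection{The potential $g^-$ near $I^+$}

For $x\in\pd$ and $s\geq0$, put
$$\rho(x,s)=-\sup_{B(x,e^{-s})}g^-,\qquad\rho(s)=\max_{p\in I^+}\rho(p,s).$$
These functions are nonnegative and nondecreasing in $s$. The supremum of a psh function on a ball is a convex function of the logarithm of the radius. Applying this in an affine chart centered at $x$, we get
\begin{equation}\label{eq_three}
\rho(x,s)\leq C(1+s),\qquad \rho(x,\lambda s)\leq C\lambda\big(1+\rho(x',s)\big)
\end{equation}
whenever $\lambda\geq1$ and $\dist(x,x')\leq e^{-s}$.

\begin{lem}\label{lem_step}
There is a constant $C_3\geq1$ such that the following holds for $x\notin I^-$.
\begin{enumerate}[\em i.]
\item If $s\geq\ell^-(x)$ and $h(x)\notin I^+$, then $\rho(x,s)\leq C\ell^-(x)+\frac1d\rho\big(h(x),s+C\ell^+(h(x))\big)$.
\item If $s\geq C_3\ell^-(x)$, then $\rho(x,s)\leq C\ell^-(x)+C\rho(h(x),s)$.
\end{enumerate}
\end{lem}

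\begin{proof}
We have $g^-=\gamma^-+\frac1dg^-\circ h$, and $\gamma^-\geq-C\ell^-(x)$ on $B(x,e^{-s})$. By \eqref{eq_lip}, $f$ maps the ball of radius $e^{-s-C\ell^+(h(x))}$ about $h(x)$ into $B(x,e^{-s})$. This gives i.

For ii., let $\Pi$ be a product of nonzero linear forms, one vanishing at each point of $I^+$, and let $H$ be the lift of $h$. The polynomial $\Pi\circ H$ is nonzero, so its modulus is at least $e^{-Cs}$ above some point $y\in B(x,e^{-s-1})$. For this point $\ell^+(h(y))\leq Cs$. By i.,
$$\rho(x,s)\leq\rho(y,s+1)\leq C\ell^-(x)+\rho(h(y),Cs).$$
If $C_3$ is large, \eqref{eq_lip} for $h$ gives $\dist(h(y),h(x))\leq e^{-s/2}$. We conclude by \eqref{eq_three}.
\end{proof}

\begin{prop}\label{prop_wiener}
If $\Sigma(f^{-1})<\infty$, then $\displaystyle\int_1^\infty\frac{\rho(s)}{s^2}\,ds<\infty$.
\end{prop}

\begin{proof}
For large $s$, let $J=J(s)$ be the largest integer $J\leq s$ such that $C_3\ell'_i\leq s$ for all $i<J$. Put $R(s)=\sum_{i<J}d^{-i}\ell_i'\geq1$. We claim that for large $s$,
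\begin{equation}\label{eq_rho}
\rho(s)\leq C\big(R(s)+sd^{-J}\big).
\end{equation}

Call $p\in I^+$ terminal if $h^i(p)\notin I^+$ for all $i\geq1$. A point of $I^+$ either has a finite $h$-orbit, in which case $g^-$ is finite at it, or reaches a terminal point in finitely many steps. By Lemma \ref{lem_step}.ii., for large $s$,
\begin{equation}\label{eq_terminal}
\rho(s)\leq C+C\max_{p\text{ terminal}}\rho(p,s),
\end{equation}
where an empty maximum is 0.

Let $p$ be terminal and $p_i=h^i(p)$. Suppose first that $\dist(p_i,I^+)>e^{-s/i^2}$ for all $1\leq i\leq J$. Then $\sum_{i=1}^{J}\ell^+(p_i)\leq Cs$. Applying Lemma \ref{lem_step}.i.\ $J$ times, and then \eqref{eq_three}, we get
$$\rho(p,s)\leq CR(s)+d^{-J}\rho(p_J,Cs)\leq C\big(R(s)+sd^{-J}\big).$$
Otherwise, let $i\in[1,J]$ be the first index with $\dist(p_i,I^+)\leq e^{-s/i^2}$. We apply Lemma \ref{lem_step}.i.\ $i-1$ times, then Lemma \ref{lem_step}.ii.\ once, and then \eqref{eq_three}. This gives
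$$\rho(p,s)\leq CR(s)+Cd^{-i}\rho(p_i,Cs)\leq CR(s)+Ci^2d^{-i}\big(1+\rho(s)\big).$$
Since $p$ is terminal, $i$ tends to infinity with $s$. So for large $s$ the term containing $\rho(s)$ is absorbed by the left hand side of \eqref{eq_terminal}. This proves \eqref{eq_rho}.

The term $d^{-i}\ell_i'$ occurs in $R(s)$ only if $s\geq\ell_i'$. Hence $\int R(s)s^{-2}ds\leq\sum d^{-i}$. Next, $J(s)=k$ implies $s<\max(k+1,C_3\ell'_k)$. Hence
$$\int d^{-J(s)}\frac{ds}{s}\leq\sum_kd^{-k}\log\max(k+1,C_3\ell_k')<\infty .\qedhere$$
\end{proof}

\subsection{Mass near the indeterminacy points}

\begin{lem}\label{lem_mass}
Let $p\in I^+$, let $s$ be large, and let $b\geq1$. Let $v,w$ be $\om$-psh functions such that $v$ is continuous, $\abs v\leq bs$, and $g^-\leq w\leq0$. Then
$$(\om_v\wedge\om_w)\big(B(p,e^{-2s})\big)\leq Cb\,\frac{1+\rho(s)}{s}.$$
\end{lem}

\begin{proof}
Take unitary affine coordinates $z$ centered at $p$. Let $m(t)$ be the mean of the psh function $w+\frac12\log(1+\abs z^2)$ on the sphere $\abs z=e^{-t}$. For $a>t$, let $n(t)$ be the mass of $dd^c\max(\log\abs z,-a)\wedge\om_w$ on $\set{\abs z<e^{-t}}$. It does not depend on $a$, and it is nonincreasing in $t$.

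The Lelong--Jensen formula \cite[Chapter III]{dem} gives $tn(t)\leq m(0)-m(t)$. By Poisson's formula and $w\geq g^-$, we have $-m(t)\leq C(1+\rho(t+1))$. Therefore
$$n(s/3)\leq C(1+\rho(s))/s .$$

Consider the cutoff function
$$\chi=\frac2s\Big(\max(\log\abs z,-s/2)-\max(\log\abs z,-s)\Big).$$
It takes values in $[0,1]$, equals 1 on $B(p,e^{-2s})$, and vanishes for $\abs z\geq e^{-s/2}$. The measure $dd^c\chi\wedge\om_w$ has total variation at most $4n(s/3)/s$. Thus
$$\int\chi\,\om_v\wedge\om_w=\int\chi\,\om\wedge\om_w+\int v\,dd^c\chi\wedge\om_w\leq Ce^{-s}+4b\,n(s/3).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conv}]
Fix $n\geq1$, $m\geq0$ and a large $M$. Put $M_j=Md^{j/2}$ and $v_n=0$, and define backwards
$$v_j=\max(\el v_{j+1},-M_j),\qquad Z_j=\set{\gamma^+\leq-(1-d^{-1/2})M_j}\qquad(0\leq j<n).$$
The functions $v_j$ are continuous and $\om$-psh. Since $v_{j+1}\geq-M_{j+1}$, we have $v_j=\el v_{j+1}>-M_j$ outside the closed set $Z_j$.

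Let $\mu_j=\om_{v_j}\wedge T^-_{m+j}$ for $0\leq j\leq n$. This is a probability measure. It has no atoms because $v_j$ is bounded. As $T^-_{m+j}$ is smooth outside a finite set, it gives no mass to curves either. So $f^*\mu_{j+1}$ is a well defined probability measure, and off a curve it equals $\om_{\el v_{j+1}}\wedge T^-_{m+j}$. Thus $\mu_j$ and $f^*\mu_{j+1}$ coincide outside $Z_j$. Having the same total mass, they give the same mass to $Z_j$.

Define open sets by $U_n=\pd$ and $U_j=f^{-1}(U_{j+1})\setminus Z_j$. By the preceding paragraph,
$$\mu_j(U_j)\geq\mu_{j+1}(U_{j+1})-\mu_j(Z_j).$$
On $U_0$ we have $v_0=g_n^+>-M$, and so $\mu_0=T_n^+\wedge T_m^-$ there. It follows that
$$(T_n^+\wedge T_m^-)\big(\set{g_n^+\leq-M}\big)\leq\sum_{j<n}\mu_j(Z_j).$$

By \eqref{eq_gamma}, $Z_j$ is covered by the balls $B(p,e^{-2s_j})$, $p\in I^+$, where $s_j=cM_j$. Since $\abs{v_j}\leq s_j/c$ and $g^-\leq g^-_{m+j}\leq0$, Lemma \ref{lem_mass} applies. The sequence $(s_j)$ is geometric and $\rho$ is nondecreasing, so
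$$\sum_{j<n}\mu_j(Z_j)\leq C\sum_{j\geq0}\frac{1+\rho(s_j)}{s_j}\leq C\int_{cM}^\infty\frac{1+\rho(s)}{s^2}\,ds .$$
This bound does not depend on $n$ or $m$. By Proposition \ref{prop_wiener} it tends to 0 as $M\to\infty$.
\end{proof}

\begin{thebibliography}{BEGZ}

\bibitem[BD]{bd} E. Bedford, J. Diller, {\em Energy and invariant measures for birational surface maps}, Duke Math. J. 128 (2005), 331--368.

\bibitem[BT]{bt} E. Bedford, B. A. Taylor, {\em Fine topology, \v{S}ilov boundary, and $(dd^c)^n$}, J. Funct. Anal. 72 (1987), 225--251.

\bibitem[BEGZ]{begz} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, {\em Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010), 199--262.

\bibitem[De]{dem} J.-P. Demailly, {\em Complex analytic and differential geometry}, online book.

\bibitem[DM]{demarco} L. DeMarco, {\em Iteration at the boundary of the space of rational maps}, Duke Math. J. 130 (2005), 169--197.

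\bibitem[DDG2]{ddg2} J. Diller, R. Dujardin, V. Guedj, {\em Dynamics of meromorphic mappings with small topological degree II: energy and invariant measure}, Comment. Math. Helv. 86 (2011), 277--316.

\bibitem[DDG3]{ddg3} J. Diller, R. Dujardin, V. Guedj, {\em Dynamics of meromorphic maps with small topological degree III: geometric currents and ergodic theory}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 235--278.

\bibitem[DF]{df} J. Diller, C. Favre, {\em Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. 123 (2001), 1135--1169.

\bibitem[DG]{dg} J. Diller, V. Guedj, {\em Regularity of dynamical Green's functions}, Trans. Amer. Math. Soc. 361 (2009), 4783--4805.

\bibitem[DDS]{dds} T.-C. Dinh, R. Dujardin, N. Sibony, {\em On the dynamics near infinity of some polynomial mappings in $\mathbb{C}^2$}, Math. Ann. 333 (2005), 703--739.

\bibitem[DS]{ds} T.-C. Dinh, N. Sibony, {\em Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. 161 (2005), 1637--1644.

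\bibitem[Du]{duj} R. Dujardin, {\em Laminar currents and birational dynamics}, Duke Math. J. 131 (2006), 219--247.

\bibitem[Fa]{favre} C. Favre, {\em Points p\'eriodiques d'applications birationnelles de $\mathbb{P}^2$}, Ann. Inst. Fourier 48 (1998), 999--1023.

\bibitem[Gr]{gromov} M. Gromov, {\em On the entropy of holomorphic maps}, Enseign. Math. 49 (2003), 217--235.

\bibitem[Gu]{guedj} V. Guedj, {\em Propri\'et\'es ergodiques des applications rationnelles}, arXiv:math/0611302.

\bibitem[GZ]{gz} V. Guedj, A. Zeriahi, {\em Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem[JR]{jr} M. Jonsson, P. Reschke, {\em On the complex dynamics of birational surface maps defined over number fields}, J. Reine Angew. Math. 744 (2018), 275--297.

\bibitem[Ka]{katok} A. Katok, {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

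\bibitem[Li]{li} X. Li, {\em Counting periodic points of rational self-maps of projective varieties}, arXiv:2611.32875.

\bibitem[LZ]{lz} M. Luo, Q. Zhou, {\em Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds}, arXiv:2610.28617.

\bibitem[Si]{sib} N. Sibony, {\em Dynamique des applications rationnelles de $\mathbb{P}^k$}, Panoramas et Synth\`eses 8 (1999), 97--185.

\end{thebibliography}

\end{document}
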